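\documentclass{amsart}

\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}

\renewcommand{\epsilon}{\varepsilon}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Fr}{\mathbf{F}}
\newcommand{\NF}{\mathcal{N}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\Rel}{\operatorname{Rel}}
\newcommand{\St}{\operatorname{St}}
\newcommand{\PL}{\operatorname{PL}}
\newcommand{\Supp}{\operatorname{Supp}}
\newcommand{\Fix}{\operatorname{Fix}}

\title[Finitely presented groups without free subgroups]
{Finitely presented groups of homeomorphisms of the real line without free subgroups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{marked group, left orderable, locally indicable, free group, Higman embedding, horocycle flow}

\subjclass[2020]{Primary: 20F60; Secondary: 20F05, 20F10, 37C85}


\begin{document}

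\begin{abstract}
We construct a finitely presented group of orientation preserving homeomorphisms of the real line that has no nonabelian free subgroup and is not locally indicable. So Linnell's conjecture fails even for finitely presented groups. The main step is a Higman embedding theorem: every finitely generated, recursively presented group without nonabelian free subgroups embeds in a finitely presented group without nonabelian free subgroups, and the embedding can be made to preserve left orderability. We apply it to a perfect group of piecewise linear homeomorphisms along the orbits of a horocycle flow.
\end{abstract}

\maketitle

\section{Introduction}

A countable group embeds in $\textup{Homeo}^+(\R)$ precisely when it is left orderable. Such a group can come arbitrarily close to being free without containing a nonabelian free subgroup. Thompson's group $F$ has no such subgroup \cite{BrinSq}, and yet free groups are limits of its markings in the space of marked groups \cite{AST,Brin}. Lodha \cite{Lodha} extended the latter fact to a large class of groups acting on the line. This article concerns the question of what forces a group acting on the line to contain a free group, rather than only approximate one.

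We denote by $\NF$ the class of groups with no nonabelian free subgroup. A group is \emph{locally indicable} if each of its nontrivial finitely generated subgroups surjects onto $\Z$. Linnell \cite[Conjecture 1.1]{Linnell} conjectured that every left orderable group in $\NF$ is locally indicable. See also \cite[Question 7]{Navas} and \cite{DNR}. Witte Morris \cite{Morris} proved this for amenable groups. The familiar left orderable groups that are not locally indicable \cite{Thurston,Bergman,HL,MBT} contain free subgroups, and the finitely presented nonamenable groups of Lodha and Moore \cite{LM}, which lie in $\NF$, are locally indicable. Our main result is the following.

\begin{thm}\label{Main}
There is a finitely presented subgroup of $\textup{Homeo}^+(\R)$ that has no nonabelian free subgroup and is not locally indicable.
\end{thm}

Finite presentability comes from a general theorem.

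\begin{thm}\label{Embed}
Every finitely generated, recursively presented group $G\in\NF$ embeds in a finitely presented group $P\in\NF$. If $G$ is left orderable, then $P$ can be chosen left orderable.
\end{thm}

Finitely generated subgroups of finitely presented groups are recursively presented. So Theorem \ref{Embed} determines the finitely generated subgroups of finitely presented groups in $\NF$, with or without orderability. Higman's theorem \cite{Higman} is the same statement for the class of all groups, but its proof uses amalgams and HNN extensions that create free subgroups. The closest earlier result we know of is due to Olshanskii and Sapir \cite{OS}, who embedded free Burnside groups of large odd exponent in finitely presented groups in $\NF$.

Theorem \ref{Main} follows by applying Theorem \ref{Embed} to the following group, which is constructed in Section 4.

\begin{thm}\label{Horo}
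There is a nontrivial, finitely generated, perfect, left orderable group in $\NF$ that has solvable word problem.
\end{thm}

We remark that the group $P$ we construct is an ascending HNN extension, so it surjects onto $\Z$. We do not know whether a nontrivial finitely presented left orderable group in $\NF$ can have finite abelianization.

The proof of Theorem \ref{Embed} rests on two ideas. The first is to run a counter machine inside a wreath product so that, modulo finitely supported functions, only a solvable group of functions appears. The second is to let the machine enumerate the relations of the very group being constructed. The price is an infinite tower of wreath products, and we exclude free subgroups from it by a length contraction argument.

Several ingredients are borrowed. Kharlampovich \cite{Kh} simulated counter machines in solvable groups, and the finite presentation of wreath products is treated in \cite{Cornulier}. Kleene's recursion theorem is used in a similar self-referential way for tilings in \cite{DRS}. Passing to an ascending HNN extension to obtain a finite presentation is as in \cite{Grigorchuk,OS}, and is a form of Mather's mapping torus trick \cite{Mather}. Groups acting along the orbits of a flow were studied by Deroin \cite{Deroin} and by Matte Bon and Triestino \cite{MBT}. The latter work with suspension flows, which have global cross sections, and their groups contain free subgroups. In Section 4 we use the horocycle flow, which has no global cross section. The method of Brin and Squier \cite{BrinSq} is used throughout.

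\section{Preliminaries}

Groups act on the right, $g^h=h^{-1}gh$ and $[g,h]=g^{-1}g^h$. The free group on a set $S$ is $\Fr(S)$. An \emph{$S$-marked group} is a quotient $A$ of $\Fr(S)$, and $\Rel(A)$ is the kernel of $\Fr(S)\to A$. A pair of elements is \emph{free} if it freely generates a free group of rank two.

We use the following properties of a nonabelian free group. Finitely many nontrivial normal subgroups have nontrivial intersection. Commuting elements are powers of a common element. If $c$ commutes with $c^k$, then $c$ commutes with $k$.

The class $\NF$ and the class of left orderable groups are both closed under subgroups, extensions and direct limits. Cartesian products of left orderable groups are left orderable, and so is any group acting faithfully on an ordered set by order preserving maps.

Call $(R,w)$ an \emph{order rule} if $R\subset\Fr(S)$ is finite and $w$ holds in every left orderable $S$-marked group in which $R$ holds. Left ordered groups are the models of a finite first order theory, so the order rules are recursively enumerable by the completeness theorem. By compactness and closure under products, $\Fr(S)/N$ is left orderable if and only if $R\subset N$ implies $w\in N$ for every order rule $(R,w)$.

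We view $F$ as the group generated by $x\mapsto x+1$ and by the map that equals $x$, $2x$, $x+1$ on $(-\infty,0]$, $[0,1]$, $[1,\infty)$ respectively. The following facts are standard \cite{CFP}. The group $F$ is finitely presented and acts transitively on increasing pairs in $D=\Z[\frac12]$. The stabilizer of $0$ is isomorphic to $F\times F$. For integers $a<b$, the subgroup $F[a,b]$ of elements supported in $[a,b]$ is isomorphic to $F$ and lies in the commutator subgroup of $F[a-1,b+1]$. If $b-a\geq2$, it is generated by the subgroups $F[m-1,m+1]$ with $a<m<b$.

Let $\Gamma$ act on a set $X$, and consider the unrestricted wreath product $A^X\rtimes\Gamma$. For $\psi\in A^X$ and $\gamma\in\Gamma$, the function $\psi^\gamma$ takes the value $\psi(z)$ at $z\cdot\gamma$. The \emph{section} of $g=\psi\gamma$ at $z$ is $g|_z=\psi(z)$. We have $(gg')|_z=g|_z\,g'|_{z\cdot g}$, so the section map at $z$ is a homomorphism on the stabilizer of $z$. To compute the section of a word, one reads it from left to right, moves $z$ by the letters in $\Gamma$, and writes down the value of each other letter at the current point.

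One wreath product is used twice. Let $\PL(\R)$ be the group of increasing piecewise linear homeomorphisms of $\R$ with finitely many breakpoints. It lies in $\NF$ by \cite{BrinSq}. It acts on the ordered set of \emph{cuts}, which are the symbols $x^-<x^+$ for $x\in\R$ together with $\pm\infty$. A \emph{step function} is a function on the cuts that changes value only between $x^-$ and $x^+$ for finitely many $x$. Let $\St(A)$ be the semidirect product of the group of $A$-valued step functions with $\PL(\R)$.

\begin{lem}\label{fixed}
Let $K$ be a free group of rank two.
\begin{enumerate}
\item Suppose that $K<A^X\rtimes\Gamma$, that $\Gamma$ preserves a total order on $X$, and that $K$ contains a nontrivial finitely supported function. Then $K$ fixes a point of $X$ at which the section map $K\to A$ is injective.
\item If $K<\St(A)$, then $K$ fixes a cut at which the section map is injective.
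\end{enumerate}
\end{lem}

\begin{proof}
Call a $K$-invariant set $O$ \emph{unfaithful} if the restriction $K\to A^O\rtimes\textup{Sym}(O)$ has nontrivial kernel. Let $c\in K$ be a nontrivial function. Then $\Supp(c)$ cannot be covered by finitely many unfaithful sets. Otherwise, a nontrivial element lying in all the kernels and in the normal closure of $c$ would be a function with empty support.

On the other hand, $O$ is unfaithful if some $k\in K$ moves $\Supp(c)\cap O$ off itself. Indeed, either $c$ lies in the kernel, or $k$ does not commute with $c$ and $[c,c^k]$ is a nontrivial element of the kernel.

For (1), take $c$ finitely supported. In an orbit with more than one point, every finite set can be moved off itself because the order is preserved. So one of the orbits meeting $\Supp(c)$ is a fixed point that is not unfaithful.

For (2), suppose that no fixed cut has an injective section map. The fixed cuts give only finitely many distinct section maps, and the map $K\to\PL(\R)$ is not injective. Take $c\neq1$ in all of these kernels. The points of $\R$ moved by $K$ form finitely many open intervals. The step function $c$ vanishes outside these intervals and near their ends. A compact subset of such an interval can be moved off itself by $K$. So the intervals are unfaithful and cover $\Supp(c)$, a contradiction.
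\end{proof}

\section{Finitely presented overgroups in the class $\NF$}

In this section we prove Theorem \ref{Embed}. Fix $G$ as in the theorem, with a finite generating set. Let $S=\{s_0,s_1,s_2\}$, and let $(W_e)_{e\in\mathbf N}$ be a standard enumeration of the recursively enumerable subsets of $\Fr(S)$. Given $e$ and an $S$-marked group $A$, we build in three stages an $S$-marked group $\Lambda(A)$ that contains $A\times G$. The index $e$ will be chosen at the end.

\medskip
{\bf The first stage.}
Let $L(A)<\St(A)$ be generated by the maps $t:x\mapsto x+1$ and $y:x\mapsto 2x$ and the functions $h(a)$ for $a\in S$. Here $h(a)$ takes the value $a$ on positive cuts and $1$ on negative cuts. The element $b(a)=h(a)^{-1}t\,h(a)\,t^{-1}$ is the function with value $a$ between $-1$ and $0$ and value $1$ elsewhere. So for $a,a'\in S$ we have
\begin{equation}\label{Lrel}
t^y=t^2,\qquad [y,h(a)]=[b(a),h(a')]=[b(a),b(a')^t]=1.
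\end{equation}
Let $L^*$ be the group presented by these generators and relations. For $w\in\Fr(S)$, define $h(w)$ and $b(w)$ by substitution, and put $T_w=t^{h(w)}$. In $L^*$ we have $t\,h(w)\,t^{-1}=h(w)b(w)$, and therefore
\begin{equation}\label{Trel}
[T_w,y]=T_w,\qquad T_w^{h(a)}=T_{wa},\qquad T_w=b(w)\,t.
\end{equation}
For each $w$, the subgroup $\langle t,y,h(w)\rangle$ of $L(A)$ is an extension of an abelian group by a group of affine maps. So its derived length is at most $3$.

\medskip
{\bf The second stage.}
We use counter machines \cite{Minsky} whose instructions are: add $1$ to a counter, subtract $1$ from a positive counter, test a counter for zero, and print a symbol. Fix such a machine with $d$ counters that never halts and has the following property. Started with $e$ in the first counter and $0$ in the others, it prints the elements of $W_e$ one after another, each followed by the symbol $\#$. Name the six letters of $S^{\pm1}$ as $a_1,\dots,a_6$, and put $a_{-1}=\#$.

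Write points of $\Z^{d+2}$ as $z=(n,x,c)$ with $c\in\Z^d$, and call $n$ the \emph{time}. Distances are taken in the $\ell^1$ norm. The \emph{cones} are the sets
$$E_j=\Big\{(n,jn,c)\ \Big|\ c_i\geq0,\ \sum_i c_i\leq n\Big\}\quad(-1\leq j\leq6),$$
$$E_{0,i}=\{z\in E_0\mid c_i=0\}\quad(1\leq i\leq d).$$
Each cone is the set of nonnegative integer combinations of at most $d+1$ linearly independent vectors of time $1$.

We turn the machine into a \emph{walker} on $\Z^{d+2}$. It starts at $z_e=(e+1,0,e,0,\dots,0)$, and each step increases the time by $1$. It executes the counter instructions on the coordinates $c$, with $x=0$. It tests the $i$th counter by asking whether its position lies in $E_{0,i}$.

To print $a_j$, the walker makes an \emph{excursion} with $c$ fixed. In the outward state it adds $j+\operatorname{sign}(j)$ to $x$ at each step until its position lies in $E_j$. At that point it \emph{emits} $a_j$ and takes one step with $x$ fixed. It then moves $x$ towards $0$ by unit steps until its position lies in $E_0$, takes one more step, and resumes the program.

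Thus the walker has finitely many states. In state $q$ it asks whether its position lies in a cone $C_q$, and the answer determines its displacement and its next state. Every step has length at most $8$. An excursion for $a_j$ begun at time $n$ emits at time $(1+|j|)n$, so each emission time is at least twice the previous one.

Let $\omega(n)\in\Fr(S)$ be the product of the letters, other than $\#$, emitted before time $n$. The coordinate $x$ is negative only during excursions for $\#$. During these, $\omega(n)$ is a product of elements of $W_e$.

The \emph{lamps} are the functions $\Z^{d+2}\to L^*$ supported at the origin whose value is $t$, $y$ or some $h(a)$. The \emph{fields} are the following functions, each equal to $1$ where not specified.
\begin{enumerate}
\item For each cone $C$, the function $Y_C$ equals $y$ on $C$.
\item For $1\leq j\leq6$, the function $H_j$ equals $h(a_j)$ on $E_j$. The function $H_{-1}$ equals $t$ on $E_{-1}$.
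\item For each state $q$, the function $\Phi_q$ equals $T_{\omega(n)}$ at $z=(n,x,c)$ if the walker visits $z$ in state $q$.
\end{enumerate}

The fields satisfy recurrences. Write $\psi^v(z)=\psi(z-v)$. Suppose that $\psi$ is a field of type (1) or (2), and that its cone is spanned by $v_1,\dots,v_r$. By inclusion and exclusion,
\begin{equation}\label{rec1}
\psi=\lambda\prod_{\emptyset\neq I\subset\{1,\dots,r\}}(\psi^{v_I})^{(-1)^{|I|+1}},\qquad v_I=\sum_{i\in I}v_i,
\end{equation}
where $\lambda$ is a lamp or the inverse of a lamp.

By \eqref{Trel}, the functions $[\Phi_q,Y_{C_q}]$ and $\Phi_q[\Phi_q,Y_{C_q}]^{-1}$ are the restrictions of $\Phi_q$ to $C_q$ and to its complement. Call them $\Phi_q^+$ and $\Phi_q^-$, with one exception: if $q$ is an outward state for a letter $a_j$ with $j\geq1$, put $\Phi_q^+=[\Phi_q,Y_{C_q}]^{H_j}$. Then
\begin{equation}\label{rec2}
\Phi_{q'}=\lambda_{q'}\prod(\Phi_q^{\pm})^{v(q,\pm)}.
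\end{equation}
The product runs over the states $q$ and answers $\pm$ that lead to $q'$, and $v(q,\pm)$ is the corresponding displacement. The factor $\lambda_{q'}$ is the lamp $t$ translated to $z_e$ if $q'$ is the initial state, and is trivial otherwise. At each point at most one factor is nontrivial.

The identities \eqref{rec1} and \eqref{rec2} hold with values in $L^*$. If $W_e\subset\Rel(A)$, then with values in $L(A)$ we also have
\begin{equation}\label{marker}
[\Phi_q^+,H_{-1}]=1\qquad\text{for each outward state $q$ for $\#$,}
\end{equation}
because $T_{\omega(n)}=t$ in $L(A)$ whenever $\#$ is emitted.

Let $X=D^{d+2}$. Let $F^{d+2}$ act on $X$ coordinatewise, using in each coordinate the action of $F$ rescaled by $\frac12$. Then each standard generator moves points by at most $\frac12$, and the group contains the translations by $\Z^{d+2}$. For each of the $d+1$ coordinates other than time, let $\alpha_i\in F^{d+2}$ be translation by $\frac12$ in that coordinate. Let $\beta_i$ agree with $\alpha_i$ on points of time $0$ and fix all other points. Put $\Gamma=\langle F^{d+2},\beta_1,\dots,\beta_{d+1}\rangle$.

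The group $\Gamma$ preserves the lexicographic order on $X$ and has solvable word problem. The kernel of its action on time consists of functions $D\to F^{d+1}$ that are constant outside a finite set. Finitely generated subgroups of this kernel embed in finite powers of $F$, so $\Gamma\in\NF$.

Extend the lamps and fields by $1$ to $X$. Let $S_M$ consist of the lamps, the fields and the above generators of $\Gamma$. Let $M(A)$ be the $S_M$-marked subgroup of $L(A)^X\rtimes\Gamma$ that they generate. We denote the lamps by their values.

\begin{lem}\label{finite}
There is a finite set $R_e\subset\Fr(S_M)$, computable from $e$, with the following properties.
\begin{enumerate}
\item If $W_e\subset\Rel(A)$, then $R_e$ holds in $M(A)$.
\item In $\langle S_M\mid R_e\rangle$, the lamps satisfy \eqref{Lrel}, and $b(r)$ commutes with $b(a)$ for all $r\in W_e$ and $a\in S$.
\end{enumerate}
\end{lem}

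\begin{proof}
The stabilizer of the origin in $F^{d+2}$ is finitely generated and has $3^{d+2}$ orbits on $X$. Let $R_e$ consist of the following relations.
\begin{itemize}
\item[(a)] The relations \eqref{Lrel} among the lamps, and a finite presentation of $F^{d+2}$.
\item[(b)] The lamps commute with the generators of the stabilizer. For one point $z\neq0$ in each other orbit of the stabilizer, they commute with the lamps translated to $z$.
\item[(c)] Each $\beta_i$ commutes with all the $\alpha_k$, and $\beta_i\alpha_i^{-1}$ commutes with the lamps.
\item[(d)] For each field $\psi$ and each $1\leq k\leq d+1$, the translate $\psi^{(k,0,0)}$ commutes with the lamps and with all the $\beta_i$.
\item[(e)] The relations \eqref{rec1}, \eqref{rec2} and \eqref{marker}.
\end{itemize}
Only the word for the translation to $z_e$ depends on $e$. The fields are supported at nonnegative times, so (1) is clear.

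Now work in $\langle S_M\mid R_e\rangle$. By (a) and (b), conjugating the lamps by $F^{d+2}$ gives for each $z\in X$ a well defined homomorphic image $L_z$ of $L^*$. The groups $L_z$ and $L_{z'}$ commute for $z\neq z'$. We show the following for every field $\psi$ and every $z\in\Z^{d+2}$ of time at least $-d-1$.
\begin{itemize}
\item[$(*)$] Conjugation by $\psi$ acts on $L_z$ as conjugation by the image of $\psi(z)$ in $L_z$.
\end{itemize}

By (c), the element $\beta_i\alpha_i^{-1}$ centralizes every conjugate of $L_0$ by a word in the $\alpha_k$. So if $z$ has time $0$, then $L_z$ is a conjugate of $L_0$ by a word in the $\beta_i$. By (d), it follows that $\psi$ centralizes $L_z$ whenever the time of $z$ lies in $[-d-1,-1]$. This is $(*)$ for those $z$.

We proceed by induction on the time. The right hand sides of \eqref{rec1} and \eqref{rec2} are words in translated lamps and in fields translated by vectors of time between $1$ and $d+1$. Each of these acts on $L_z$ as conjugation by its value at $z$. The recurrences hold with values in $L^*$, so $(*)$ holds at $z$.

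Let $r_1,r_2,\dots$ be the words printed by the machine. Let $z$ be the point where the $k$th $\#$ is emitted, and put $\omega=r_1\cdots r_k$. By $(*)$ and \eqref{marker}, the element
$$[T_\omega,t]=\big(b(\omega)^{-1}b(\omega)^t\big)^t$$
is central in $L_z$, and hence in $L_0$. By \eqref{Lrel}, $b(\omega)^t$ commutes with each $b(a)$. Therefore so does $b(\omega)$. This holds for every $k$, which proves (2).
\end{proof}

Let $\KK$ be the kernel of the map $\Fr(S_M)\to\Gamma$, and let $\KK^{(3)}$ be its third derived subgroup. Both are recursively enumerable.

\begin{lem}\label{support}
Given $e$ and $w\in\KK^{(3)}$, one can compute a finite set $Z\subset X$ such that $w|_z=1$ in $L(A)$ for all $z\notin Z$ and all $A$.
\end{lem}

\begin{proof}
A search finds $\ell\geq1$ such that $w$ lies in the third derived subgroup of the group generated by the elements of $\KK$ of length at most $\ell$. Then $w|_z\in V^{(3)}$, where $V<L(A)$ is generated by the values of the lamps and fields within distance $\ell$ of $z$. We show that $V^{(3)}=1$ if $z=(n,x,c)$ has $n>240\ell$.

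If $E_j$ passes within distance $20\ell$ of $z$, then $|x-jn|\leq120\ell$. So this happens for at most one $j$. Since $n+\ell<2(n-\ell)$, at most one emission occurs at a time in $[n-\ell,n+\ell]$.

Suppose that the fields $\Phi_q$ take values $T_\omega$ and $T_{\omega a_j}$ within distance $\ell$ of $z$, on either side of an emission of $a_j$. This emission takes place in $E_j$, within distance $17\ell$ of $z$. So $H_j$ is the only field of type (2) that can contribute to $V$, and $V\leq\langle y,T_\omega,h(a_j)\rangle$.

Otherwise the fields $\Phi_q$ contribute at most one value $T_\omega$, and at most one field of type (2) contributes. In all cases, therefore, $V$ lies in a group of the form
$$\langle y,T_\omega,h(a)\rangle=\langle y,t,h(\omega a\omega^{-1})\rangle^{h(\omega)}\qquad\text{or}\qquad\langle y,T_\omega,t\rangle\leq\langle y,t,h(\omega)\rangle.$$
These groups have derived length at most $3$.

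Finally, the supports of the lamps and fields contain only finitely many points below any given time, and these points are computable. So we can list the finitely many $z$ of time at most $240\ell$ that some prefix of $w$ carries into one of the supports. Let $Z$ be this list.
\end{proof}

We do not claim that the relations of $M(A)$ can be enumerated from those of $A$. For this reason we also use a cover. Let $\widetilde M(A)$ be the image of $\Fr(S_M)$ in the product $M(A)\times\Fr(S_M)/\KK^{(3)}$. Note that the second factor lies in $\NF$.

\medskip
{\bf The third stage.}
Let $B$ be a group marked by $g_1,\dots,g_l$. Let $C(B)$ be the following $S$-marked subgroup of $\St(B)$. The elements $s_1,s_2$ are the generators of $F$. The element $s_0$ is the step function with value $g_i$ between $2i$ and $2i+1$ for $1\leq i\leq l$, and value $1$ elsewhere.

If $\gamma\in F$ is supported near $2i+1$ and moves this point to the right, then $s_0^{-1}s_0^\gamma$ equals $g_i$ on a short interval with dyadic endpoints and is trivial elsewhere. Conjugating by an element of $F$, we obtain a word $\mu(g_i)\in\Fr(S)$, independent of $B$, that equals $g_i$ between $0$ and $1$ and is trivial elsewhere. Thus $\mu$ defines an embedding of $B$ in $C(B)$. We put
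$$\Lambda(A)=C\big(M(A)\times G\big),\qquad\widetilde\Lambda(A)=C\big(\widetilde M(A)\times G\big).$$

Define endomorphisms $\eta,\sigma$ of $\Fr(S)$ by $\eta(a)=\mu(h(a))$ and $\sigma(a)=\mu(b(a))$. Each of them induces an embedding of $A$ in $\Lambda(A)$. If $A$ and $G$ are left orderable, then so is $\Lambda(A)$. As a marked group, $\Lambda(A)$ is a quotient of $\widetilde\Lambda(A)$. The sections of a word are words that do not depend on $A$. So if $A'$ is a marked quotient of $A$, then $\Lambda(A')$ is a marked quotient of $\Lambda(A)$.

\begin{lem}\label{effective}
Uniformly in $e$, one can enumerate a set of pairs $(R,w)$, with $R\subset\Fr(S)$ finite, such that the following holds for every $A$. A word $w$ is trivial in $\widetilde\Lambda(A)$ if and only if $R\subset\Rel(A)$ for one of the pairs $(R,w)$.
\end{lem}

\begin{proof}
A word is trivial in $C(B)$ if and only if its image in $F$ is trivial and its sections are trivial in $B$. It has finitely many distinct sections, and they are computable. The same applies to $L(A)$. The relations of $G$ are recursively enumerable. A word is trivial in $\widetilde M(A)$ if and only if it lies in $\KK^{(3)}$ and its sections at the points of the set $Z$ from Lemma \ref{support} are trivial in $L(A)$. Composing these reductions proves the lemma.
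\end{proof}

The next lemma is what excludes free subgroups. The difficulty is that the sections of $\Phi_q$ are arbitrarily long words.

\begin{lem}\label{contraction}
Suppose that $W_e\subset\Rel(A)$ and that the words $u,v\in\Fr(S)$ form a free pair in $\widetilde\Lambda(A)$. Then there are words $u',v'$ that form a free pair in $A$ and satisfy $|u'|+|v'|<|u|+|v|$.
\end{lem}

\begin{proof}
By Lemma \ref{fixed}(2), the sections of $u,v$ at some fixed cut form a free pair in $\widetilde M(A)\times G$. Only the letters $s_0^{\pm1}$ contribute to these sections, and $u,v$ are not both powers of $s_0$. A nonabelian free subgroup of a finite direct product embeds in one of the factors, and $G$ and $\Fr(S_M)/\KK^{(3)}$ lie in $\NF$. So we obtain words $u_1,v_1\in\Fr(S_M)$ that form a free pair in $M(A)$, with $|u_1|+|v_1|<|u|+|v|$.

Since $\Fr(S_M)/\KK^{(3)}\in\NF$, Lemma \ref{support} shows that $\langle u_1,v_1\rangle$ contains a nontrivial finitely supported function. By Lemma \ref{fixed}(1), there is a point $z$, fixed by $u_1$ and $v_1$, at which their sections form a free pair in $L(A)$. By Lemma \ref{fixed}(2), there is then a fixed cut $\xi$ such that
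$$u_2=(u_1|_z)|_\xi,\qquad v_2=(v_1|_z)|_\xi$$
form a free pair in $A$. It suffices to find $g\in A$ such that $u_2^g$ and $v_2^g$ have word lengths at most $|u_1|$ and $|v_1|$.

Let $X_*$ be the union of $E_{-1}$ and the path of the walker. It is a subset of $\Z^{d+2}$ that contains the origin. Define $\bar\omega:X_*\to A$ to be $\omega(n)$ on the path and $1$ on $E_{-1}$. This is consistent, since $\omega(n)=1$ in $A$ during excursions for $\#$. We claim that
\begin{equation}\label{lip}
|\bar\omega(z')^{-1}\bar\omega(z'')|\leq\|z'-z''\|\qquad(z',z''\in X_*).
\end{equation}
If both points lie on the path, this holds because at most one letter is emitted per unit of time. Suppose that $z'=(n,x,c)$ lies on the path, that $\bar\omega(z')\neq1$, and that $z''\in E_{-1}$. Then $x\geq0$. The linear form $n+x$ vanishes on $E_{-1}$, so $\|z'-z''\|\geq n\geq|\omega(n)|$. This proves \eqref{lip}.

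We compute $u_2$ by reading $u_1$ from left to right, keeping track of a current point and a current cut. These begin and end at $z$ and $\xi$. A letter in $\Gamma$ moves the point by at most $\frac12$ and contributes nothing. Any other letter acts through its value at the current point $z'$. If this value is nontrivial, there are three cases.
\begin{itemize}
\item A value $y^{\pm1}$ preserves the sign of the cut and contributes nothing.
\item A value $h(a)^{\pm1}$ fixes the cut. It contributes one letter if the cut is positive, and nothing otherwise.
\item In the remaining case $z'\in X_*$, and the value is $T_{\bar\omega(z')}^{\pm1}$. It contributes $\bar\omega(z')$ if the cut changes from negative to positive, $\bar\omega(z')^{-1}$ if it changes from positive to negative, and nothing otherwise.
\end{itemize}
Consider a change to the negative side at a point $z'$, followed by the next change of sign at a point $z''$. Together with the letters in between, they contribute $\bar\omega(z')^{-1}\bar\omega(z'')$. By \eqref{lip}, its length is at most the number of letters of $\Gamma$ read in between. If $\xi$ is positive, this shows that $|u_2|\leq|u_1|$. The same holds for $v_2$, and we take $g=1$.

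If $\xi$ is negative, the first and last changes of sign are unpaired. Let $z_*$ be a point of $X_*$ nearest to $z$, and put $g=\bar\omega(z_*)$. Suppose that the first change occurs at $z'$, after $k$ letters of $\Gamma$. Then
$$|g^{-1}\bar\omega(z')|\leq\|z_*-z'\|\leq2\|z-z'\|\leq k.$$
The last change is handled in the same way. So $|u_2^g|\leq|u_1|$, and likewise $|v_2^g|\leq|v_1|$.
\end{proof}

We can now finish the proof of Theorem \ref{Embed}. We treat the case where $G$ is left orderable. For the general case, omit condition (4) below and all references to orders.

For each $e$, let $N_e$ be the smallest normal subgroup $N$ of $\Fr(S)$ that satisfies the following.
\begin{enumerate}
\item $N$ contains $\mu(R_e)$ and the images under $\mu$ of the relations of $G$.
\item $\eta(N)\subset N$.
\item $\Rel\big(\widetilde\Lambda(\Fr(S)/N)\big)\subset N$, where $\widetilde\Lambda$ is formed using $e$.
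\item $\Fr(S)/N$ is left orderable.
\end{enumerate}
By Lemma \ref{effective} and Section 2, these conditions say that $N$ is closed under a recursively enumerable set of rules, each with finitely many premises. So $N_e$ exists and is recursively enumerable, uniformly in $e$. By Kleene's recursion theorem \cite{Rogers}, there is an index $e$ with $W_e=N_e$. Fix this $e$, write $W=W_e$, and put
$$U=\Fr(S)/W,\qquad P=\big\langle S,p\ \big|\ \mu(R_e),\ a^p=\sigma(a)\text{ for }a\in S\big\rangle.$$

{\bf Claim}: The finitely presented group $P$ lies in $\NF$, is left orderable, and contains $G$.

\medskip
{\bf Subclaim 1}: $U\in\NF$.

Suppose not, and choose words $u,v$ that form a free pair in $U$ with $|u|+|v|$ minimal. By (3), $U$ is a marked quotient of $\widetilde\Lambda(U)$, so $u,v$ form a free pair in $\widetilde\Lambda(U)$. Since $W_e=\Rel(U)$, Lemma \ref{contraction} gives a shorter free pair in $U$. This is a contradiction.

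\medskip
{\bf Subclaim 2}: The map $\sigma$ induces an endomorphism of $U$, and the relations $W$ hold in $P$.

Put $\theta=\mu(t)$. By Lemma \ref{finite}(2) and \eqref{Trel}, the relations $\mu(R_e)$ imply
\begin{equation}\label{sigma}
\sigma(w)=\eta(w)^{-1}\,\theta\,\eta(w)\,\theta^{-1}\qquad\text{for all }w\in\Fr(S).
\end{equation}
Together with (1) and (2), this gives $\sigma(W)\subset W$.

By Lemma \ref{finite}(2) again, $\sigma(r)$ commutes with $\sigma(a)$ in $P$ for all $r\in W$ and $a\in S$. Conjugating by $p^{-1}$, we see that every element of $W$ commutes with $S$ in $P$. Apply this to $\eta(r)\in W$. Then \eqref{sigma} gives $\sigma(r)=1$ in $P$. Since $\sigma(r)=r^p$, we conclude that $r=1$ in $P$.

\medskip
It follows that $P$ is the mapping torus of the endomorphism $\sigma$ of $U$. That is, $P=U_\infty\rtimes\Z$, where $U_\infty$ is the direct limit of the sequence $U\xrightarrow{\sigma}U\xrightarrow{\sigma}\cdots$. By Subclaim 1 and condition (4), $P$ lies in $\NF$ and is left orderable. By (1), $\mu$ defines a homomorphism $G\to U$. It remains to prove the following.

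\medskip
{\bf Subclaim 3}: If $g\in G$ is nontrivial, then $\sigma^j(\mu(g))\neq1$ in $U$ for every $j\geq0$.

Let $U_0$ be the trivial $S$-marked group, and put $U_{k+1}=\Lambda(U_k)$. Each $U_k$ is left orderable and is a marked quotient of $U_{k+1}$. We show by induction that $W\subset\Rel(U_k)$. This is trivial for $k=0$. Assuming it for $k$, we check that $N=\Rel(U_{k+1})$ satisfies (1)--(4).

Condition (1) follows from Lemma \ref{finite}(1), since $W_e\subset\Rel(U_k)$. If $r\in N$, then $r$ is trivial in $U_k$, so $\eta(r)$ is trivial in $\Lambda(U_k)$. This is (2). Condition (3) follows from the marked quotient maps $\widetilde\Lambda(U_{k+1})\to U_{k+2}\to U_{k+1}$, and (4) is clear. By the minimality of $W$, we get $W\subset N$.

So each $U_k$ is a marked quotient of $U$. Now $\mu(g)\neq1$ in $U_1$, and $\sigma$ embeds $U_k$ in $U_{k+1}$. Hence $\sigma^j(\mu(g))\neq1$ in $U_{j+1}$, and therefore in $U$. This proves the Claim, and with it Theorem \ref{Embed}.

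\section{The case of the horocycle flow}

In this section we prove Theorem \ref{Horo}. The notation is independent of Section 3.

Let $\Delta<\textup{PSL}_2(\R)$ be a cocompact lattice whose entries are algebraic numbers, such as the $(2,3,7)$ triangle group. Let $Y=\Delta\backslash\textup{PSL}_2(\R)$, with a metric induced by a left invariant Riemannian metric. For $y\in Y$, write
$$y+t=y\begin{pmatrix}1&t\\0&1\end{pmatrix},\qquad ya_s=y\begin{pmatrix}e^{s/2}&0\\0&e^{-s/2}\end{pmatrix},$$
so that $(y+t)a_s=ya_s+e^{-s}t$. By Hedlund's theorem \cite{Hedlund}, every orbit of the flow $y\mapsto y+t$ is dense. We call these orbits \emph{leaves}. Each leaf is a copy of $\R$, and each nonempty open subset of $Y$ meets all leaves with uniformly bounded gaps.

Let $\PL(Y)$ be the group of homeomorphisms $g$ of $Y$ with the following properties.
\begin{enumerate}
\item There is a continuous function $\tau_g:Y\to\R$ with $y\cdot g=y+\tau_g(y)$.
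\item On each leaf, $g$ is increasing and piecewise linear.
\item The number of breakpoints of $g$ in leaf segments of length $1$ is bounded.
\end{enumerate}
This group acts faithfully on each leaf, so it is left orderable. We first show that it lies in $\NF$. We begin with a uniform version of the Brin--Squier theorem. Let $B_n$ be the ball of radius $n$ in the free group $\Fr_2$.

\begin{lem}\label{uniform}
For each $N$ there are a nontrivial word $w\in\Fr_2$ and a number $\ell$ with the following property. Let $\Fr_2$ act on $\R$ by increasing piecewise linear homeomorphisms, and let $x\in\R$. If the two generators have at most $N$ breakpoints in the convex hull of $x\cdot B_\ell$, then $w$ fixes $x$.
\end{lem}

\begin{proof}
We first find $n$ with the following property. If $I$ is a compact interval and the generators have at most $N$ breakpoints in the convex hull of $I\cdot B_n$, then some nontrivial element of $B_n$ fixes $I$ pointwise.

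Suppose that there is a counterexample for each $n$, and take an ultraproduct. We obtain a faithful action of $\Fr_2$ on a convex subset $O$ of an ordered field, in which the generators have finitely many breakpoints. Here $O$ is the convex hull of $I\cdot\Fr_2$. The convex hulls of the orbits partition $O$. On a part that contains no breakpoint the action is affine, so $\Fr_2''$ acts trivially.

Let $C$ be one of the finitely many other parts, and suppose that it is not a point. Then $C$ has no largest or smallest element, and every element of $\Fr_2$ is affine near both ends of $C$. So a nontrivial $c\in\Fr_2''$ is the identity near both ends. Either $c$ is trivial on $C$, or some $k$ moves its support in $C$ off itself. In the second case $[c,c^k]\neq1$ is trivial on $C$. Intersecting finitely many nontrivial normal subgroups, we contradict faithfulness. So $n$ exists.

Now choose $w\neq1$ that lies in the normal closure of every nontrivial element of $B_n$. There is an $r$ such that $w$ fixes $x$ whenever one of these elements fixes $x\cdot B_r$ pointwise. Take $\ell=r+n$, and apply the above to the convex hull $I$ of $x\cdot B_r$.
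\end{proof}

For the next two lemmas, suppose that $H<\PL(Y)$ is a nonabelian free group.

\begin{lem}\label{cyclic}
The stabilizer in $H$ of each point of $Y$ is cyclic.
\end{lem}

\begin{proof}
Suppose that a free pair $a,b$ fixes $y$. Let $N$ bound their total number of breakpoints in unit segments, and take $w,\ell$ from Lemma \ref{uniform}. For $y'$ near $y$, the set $y'\cdot B_\ell$ lies in a unit segment. So $c=w(a,b)$ fixes a neighbourhood of $y$ pointwise.

One of $c^a,c^b$ forms a free pair with $c$, and this pair also fixes a neighbourhood of $y$ pointwise. That neighbourhood meets all leaves with bounded gaps. Hence the orbits of the new pair lie in segments of bounded length, which contain a bounded number of its breakpoints. By Lemma \ref{uniform}, the new pair satisfies a nontrivial relation. This is a contradiction.
\end{proof}

\begin{lem}\label{sign}
If $u,v\in H$ do not commute, then $\tau_v$ has constant sign on $\Fix(u)\subset Y$.
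\end{lem}

\begin{proof}
By Lemma \ref{cyclic}, $\tau_v$ does not vanish on $\Fix(u)$. Suppose that both of the compact sets $A^\pm=\Fix(u)\cap\{\pm\tau_v>0\}$ are nonempty. Choose $\kappa>0$ with $|\tau_v|\geq3\kappa$ on $\Fix(u)$. Choose $\delta>0$ such that the values of $\tau_v$ at points within distance $\delta$ differ by less than $\kappa$.

\medskip
{\bf Claim}: Let $\gamma_s(t)=y_s+\lambda_st$, where $y_s\in Y$ and $\lambda_s>0$ depend continuously on $s\in[0,1]$. Let $l<t_0<r$, and suppose that $\gamma_s(t)$ is within distance $\delta$ of $\gamma_0(t)$ for all $s$ and all $t\in[l,r]$. Suppose that $\gamma_0(t_0)\in A^+$, and that $\tau_v\circ\gamma_0\geq-\kappa$ on $[l,r]$ with equality at $l$ and $r$. Then $\gamma_1([l,r])$ meets $A^+$. The same holds with all signs reversed.

\medskip
We have $\tau_v>-2\kappa$ on $\gamma_1([l,r])$, so this segment misses $A^-$. Suppose that it misses $A^+$ as well. Through $\gamma_s$, the element $u$ induces a homeomorphism $u_s$ of $\R$ that depends continuously on $s$. Since $u_1$ has no fixed point in $[l,r]$, there is an integer $n\neq0$ with $l\cdot u_1^n>r$. Let $\pi:\R\to[t_0,r]$ be the nearest point projection. On the rectangle $[0,1]\times[l,t_0]$, consider
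$$f_1(s,t)=\tau_v(\gamma_s(t)),\qquad f_2(s,t)=\tau_v\big(\gamma_s(\pi(t\cdot u_s^n))\big).$$
For every $s$, the function $\tau_v\circ\gamma_s$ is negative at $l$ and $r$ and positive at $t_0$. So $f_1$ has opposite signs on the sides $t=l$ and $t=t_0$. Since $u_0$ fixes $t_0$, we have $f_2>0$ on the side $s=0$. By the choice of $n$, we have $f_2<0$ on the side $s=1$.

By the Poincar\'e--Miranda theorem, $f_1$ and $f_2$ have a common zero $(s,t)$. There $\pi(t\cdot u_s^n)$ is not an endpoint of $[t_0,r]$, so it equals $t\cdot u_s^n$. Hence $\gamma_s(t)$ is fixed by both $v$ and $u^nvu^{-n}$. These elements do not commute, which contradicts Lemma \ref{cyclic}. This proves the Claim.

\medskip
The open sets $\{\tau_v>\kappa\}$ and $\{\tau_v<-\kappa\}$ meet every leaf with bounded gaps. So each $y\in A^+$ lies in a segment $y+[l,r]$ as in the Claim. Apply the Claim with $\lambda_s=1$ along short paths starting at $y$. It shows that $y'+[l,r]$ meets $A^+$ for all $y'$ in a neighbourhood of $y$. Hence $A^+$ meets every leaf with bounded gaps, and likewise so does $A^-$.

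Fix $y\in Y$ and $T>1$, and put $\Gamma_s(t)=(y+t)a_s$. Let $m(s)$ be the largest number of points $t_1<\dots<t_m$ in $[0,T]$ whose images under $\Gamma_s$ lie alternately in $A^+$ and $A^-$. By the previous paragraph, $m(0)$ grows at least linearly in $T$. For $s\geq\log T$, the segment $\Gamma_s([0,T])$ has length at most $1$. Since $A^+$ and $A^-$ are disjoint compact sets, $m(s)$ is then bounded independently of $T$.

Choose $\epsilon>0$ such that $a_s$ moves each point of $Y$ by at most $\delta$ for $0\leq s\leq\epsilon$. We show that $m(s+\epsilon)\geq m(s)-2$. This gives $m(0)=O(\log T)$, a contradiction.

Take $t_1<\dots<t_m$ realizing $m(s)$. For $1<i<m$ with $\Gamma_s(t_i)\in A^\pm$, let $(l_i,r_i)$ be the component of $\{\pm\tau_v\circ\Gamma_s>-\kappa\}$ that contains $t_i$. Its closure lies in $(t_{i-1},t_{i+1})$. The Claim gives $t_i'\in[l_i,r_i]$ with $\Gamma_{s+\epsilon}(t_i')\in A^\pm$. Then $\pm\tau_v(\Gamma_s(t_i'))>2\kappa$, so $t_i'\notin[l_{i+1},r_{i+1}]$ when $i+1<m$. Since $t_i'<t_{i+1}$, it follows that $t_i'<t_{i+1}'$, as required.
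\end{proof}

\begin{lem}\label{nofree}
The group $\PL(Y)$ lies in $\NF$.
\end{lem}

\begin{proof}
Let $H$ be as above, and identify one leaf with $\R$. By H\"older's theorem \cite{DNR}, a group acting freely on $\R$ is abelian. So some nontrivial $h\in H$ has a fixed point in $\R$.

Choose a conjugate of $h$ that does not commute with $h$. By Lemma \ref{cyclic}, the two fixed point sets in $\R$ are disjoint. So there are points $p<q$, one from each set, with no point of either set in between. Passing to inverses if needed, we obtain noncommuting conjugates $f,g$ of $h^{\pm1}$ such that
$$p\cdot f=p,\quad q\cdot g=q,\quad x\cdot f<x\text{ on }(p,q],\quad x\cdot g>x\text{ on }[p,q).$$
The element $fg$ moves $p$ to the right and $q$ to the left. Since $\tau_{fg}$ takes both signs on open subsets of $Y$, the fixed points of $fg$ are unbounded above in $\R$. Repeating the construction with $fg$ in place of $h$, we may assume that $f$ has a fixed point to the right of $q$. Let $r$ be the first one.

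By Lemma \ref{sign}, $r\cdot g>r$. Let $q'$ be the largest fixed point of $g$ in $[q,r)$, and pick $z\in(q',r)$. Choose $n>0$ with $z\cdot g^n>r$. Then choose $m>0$ with $z\cdot f^m<q$ and $q\cdot f^m<p\cdot g^n$. Put $u=g^nf^m$ and $v=f^mg^n$.

Since $q'\cdot u<q'$ and $z\cdot u>r>z$, the element $u$ fixes a point $x\in(q',z)$. Here $x\cdot v<q<x$. Since $p\cdot u>p$ and $q\cdot u<q$, it also fixes a point $x'\in(p,q)$. Here $x'<q\cdot f^m<p\cdot g^n<x'\cdot v$. Nontrivial commuting elements of $H$ have the same fixed points, so $u$ and $v$ do not commute. This contradicts Lemma \ref{sign}.
\end{proof}

It remains to find a suitable subgroup of $\PL(Y)$. To control its word problem, we use only semialgebraic data, always defined over the real algebraic numbers. Fix a compact semialgebraic set $\Omega\subset\textup{SL}_2(\R)$ that maps onto $Y$. Call a subset of $Y^k\times\R^l$ \emph{definable} if its preimage in $\Omega^k\times\R^l$ is semialgebraic. Call a map definable if its graph is.

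The diagonal of $Y$ is definable, and so is the flow for bounded times, because only finitely many elements of $\Delta$ are involved. By Tarski's theorem \cite{Tarski}, sets given by first order formulas in definable sets are definable, and first order sentences about finitely many given definable sets are decidable. In particular, every finitely generated group of definable homeomorphisms of $Y$ has solvable word problem.

A \emph{transversal} is a definable surface $\Sigma\subset Y$ such that $(\sigma,t)\mapsto\sigma+t$ maps $\Sigma\times(-100,100)$ homeomorphically onto an open subset of $Y$. There are no closed leaves, so a small disc in a coset of the lower triangular subgroup, through a point with algebraic entries, is a transversal. All functions on transversals below are continuous and definable. Cutoff functions and partitions of unity of this kind are obtained from distance functions by arithmetic operations, maxima and minima.

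Let $c$ and $\phi\geq0$ be functions on a transversal $\Sigma$, with $\phi$ compactly supported. Let $f\in F[-m,m]$, and assume that $|c|+m\phi\leq99$ on the support of $\phi$. Define $f[\Sigma,c,\phi]$ by
$$\sigma+c(\sigma)+\phi(\sigma)\,t\ \longmapsto\ \sigma+c(\sigma)+\phi(\sigma)\,(t\cdot f)\qquad(\phi(\sigma)>0,\ |t|\leq m),$$
and as the identity elsewhere. This is a definable element of $\PL(Y)$, and $f\mapsto f[\Sigma,c,\phi]$ is a homomorphism. Only the values of $c$ on the support of $\phi$ matter.

Choose finitely many transversals $\Sigma_i$, definable open subsets $D_i\subset\Sigma_i$, and compactly supported functions $\psi_i:\Sigma_i\to[0,1]$. We require that $\psi_i=1$ on $D_i$ and that the sets $D_i+(1,2)$ cover $Y$. A \emph{basic subgroup} is a group of the form
$$B(i,\phi)=\{f[D_i,0,\phi]\mid f\in F[-4,4]\},$$
where $\phi:D_i\to[0,2]$ is compactly supported. Let $G^*$ be the group generated by all basic subgroups. Fix $f_0\in F[-32,32]$ with $t\cdot f_0=2t$ on $[-8,8]$, and put $g_i=f_0[\Sigma_i,0,\psi_i]$.

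\begin{lem}\label{fragment}
Each $g_i$ lies in $G^*$.
\end{lem}

\begin{proof}
Write $f_0$ as a product of elements of the groups $F[m-1,m+1]$ with $|m|\leq31$. Then $g_i$ is a product of elements $f[\Sigma,c,\psi]$, where $f\in F[-1,1]$, $\Sigma=\Sigma_i$, $\psi=\psi_i$ and $c=m\psi_i$. Fix such $f$ and $c$, and abbreviate $f[\Sigma,c,\phi]$ to $f[\phi]$.

Each point of $\Sigma$ has a definable open neighbourhood $E$ on which
$$\sigma+c(\sigma)=\rho(\sigma)+c'(\rho(\sigma)).$$
Here $\rho$ is a holonomy homeomorphism from $E$ onto an open subset of some $D_j$, and $c'$ takes values in $(1,2)$. Let $\phi:E\to[0,1]$ be compactly supported, and put $\phi'=\phi\circ\rho^{-1}$. Then $f[\phi]=f[D_j,c',\phi']$.

Choose a compactly supported function $\chi:D_j\to[0,2]$ that equals $c'$ on the support of $\phi'$. Choose $k\in F[-4,4]$ with $t\cdot k=t+1$ on $[-1,1]$. Since $\phi'<\chi$ on the support of $\phi'$, the element $k[D_j,0,\chi]$ conjugates $f[D_j,0,\phi']$ to $f[\phi]$. Hence $f[\phi]\in G^*$.

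Cover the support of $\psi$ by such neighbourhoods $E_1,\dots,E_n$. Write $\psi=\alpha_1+\dots+\alpha_n$, where $\alpha_l\geq0$ is compactly supported in $E_l$. Choose compactly supported functions $\beta_l:E_l\to[0,1]$ equal to $1$ on the support of $\alpha_l$. Put $\phi_l=\alpha_1+\dots+\alpha_l$ and $\phi_0=0$. Then
$$f[\phi_{l-1}]^{-1}f[\phi_l]=f[\beta_l\phi_{l-1}]^{-1}f[\beta_l\phi_l]\in G^*.$$
Indeed, the two sides agree over the support of $\alpha_l$, and both are trivial elsewhere. Multiplying these elements gives $f[\psi]\in G^*$.
\end{proof}

By Lemma \ref{fragment}, there are finitely many basic subgroups that generate a group $G$ containing all the $g_i$. This group is nontrivial, finitely generated and left orderable, and it has solvable word problem. By Lemma \ref{nofree}, it lies in $\NF$.

Let $B(i,\phi)$ be one of the chosen basic subgroups. It is supported in $D_i+[-8,8]$, where $g_i$ acts by $\sigma+t\mapsto\sigma+2t$. So $G$ contains
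$$B(i,\phi)^{g_i}=\{f[D_i,0,\phi]\mid f\in F[-8,8]\}.$$
The commutator subgroup of this group contains $B(i,\phi)$. Therefore $G$ is perfect, which proves Theorem \ref{Horo}.

Finally, Theorem \ref{Embed} embeds $G$ in a finitely presented left orderable group $P\in\NF$. Being countable, $P$ embeds in $\textup{Homeo}^+(\R)$. Its subgroup $G$ is nontrivial, finitely generated and perfect, so $P$ is not locally indicable. This proves Theorem \ref{Main}.

\begin{thebibliography}{99}

\bibitem{AST} A. Akhmedov, M. Stein and J. Taback, \emph{Free limits of Thompson's group $F$}, Geom. Dedicata 155 (2011).

\bibitem{Bergman} G. M. Bergman, \emph{Right orderable groups that are not locally indicable}, Pacific J. Math. 147 (1991).

\bibitem{Brin} M. G. Brin, \emph{The free group of rank 2 is a limit of Thompson's group $F$}, Groups Geom. Dyn. 4 (2010).

\bibitem{BrinSq} M. G. Brin and C. C. Squier, \emph{Groups of piecewise linear homeomorphisms of the real line}, Invent. Math. 79 (1985).

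\bibitem{CFP} J. W. Cannon, W. J. Floyd and W. R. Parry, \emph{Introductory notes on Richard Thompson's groups}, Enseign. Math. 42 (1996).

\bibitem{Cornulier} Y. de Cornulier, \emph{Finitely presented wreath products and double coset decompositions}, Geom. Dedicata 122 (2006).

\bibitem{Deroin} B. Deroin, \emph{Almost-periodic actions on the real line}, Enseign. Math. 59 (2013).

\bibitem{DNR} B. Deroin, A. Navas and C. Rivas, \emph{Groups, orders, and dynamics}, arXiv:1408.5805.

\bibitem{DRS} B. Durand, A. Romashchenko and A. Shen, \emph{Fixed-point tile sets and their applications}, J. Comput. System Sci. 78 (2012).

\bibitem{Grigorchuk} R. I. Grigorchuk, \emph{An example of a finitely presented amenable group not belonging to the class $EG$}, Sb. Math. 189 (1998).

\bibitem{Hedlund} G. A. Hedlund, \emph{Fuchsian groups and transitive horocycles}, Duke Math. J. 2 (1936).

\bibitem{Higman} G. Higman, \emph{Subgroups of finitely presented groups}, Proc. Roy. Soc. London Ser. A 262 (1961).

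\bibitem{HL} J. Hyde and Y. Lodha, \emph{Finitely generated infinite simple groups of homeomorphisms of the real line}, Invent. Math. 218 (2019).

\bibitem{Kh} O. G. Kharlampovich, \emph{A finitely presented solvable group with unsolvable word problem}, Izv. Akad. Nauk SSSR Ser. Mat. 45 (1981).

\bibitem{Linnell} P. A. Linnell, \emph{Left ordered groups with no nonabelian free subgroups}, J. Group Theory 4 (2001).

\bibitem{Lodha} Y. Lodha, \emph{Approximating nonabelian free groups by groups of homeomorphisms of the real line}, arXiv:2001.05413.

\bibitem{LM} Y. Lodha and J. T. Moore, \emph{A nonamenable finitely presented group of piecewise projective homeomorphisms}, Groups Geom. Dyn. 10 (2016).

\bibitem{Mather} M. Mather, \emph{Counting homotopy types of manifolds}, Topology 4 (1965).

\bibitem{MBT} N. Matte Bon and M. Triestino, \emph{Groups of piecewise linear homeomorphisms of flows}, Compos. Math. 156 (2020).

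\bibitem{Minsky} M. L. Minsky, \emph{Computation: finite and infinite machines}, Prentice-Hall, 1967.

\bibitem{Morris} D. Witte Morris, \emph{Amenable groups that act on the line}, Algebr. Geom. Topol. 6 (2006).

\bibitem{Navas} A. Navas, \emph{Group actions on 1-manifolds: a list of very concrete open questions}, Proceedings of the ICM 2018, arXiv:1712.06462.

\bibitem{OS} A. Yu. Olshanskii and M. V. Sapir, \emph{Non-amenable finitely presented torsion-by-cyclic groups}, Publ. Math. Inst. Hautes \'Etudes Sci. 96 (2002).

\bibitem{Rogers} H. Rogers, \emph{Theory of recursive functions and effective computability}, McGraw-Hill, 1967.

\bibitem{Tarski} A. Tarski, \emph{A decision method for elementary algebra and geometry}, University of California Press, 1951.

\bibitem{Thurston} W. P. Thurston, \emph{A generalization of the Reeb stability theorem}, Topology 13 (1974).

\end{thebibliography}

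\end{document}
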